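\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{qtn}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hfr}{\mathcal{H}^{\mathrm{fr}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\om}{\omega}
\newcommand{\id}{\mathrm{id}}
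\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Non-finiteness of $\Ham(\CP^n)$]{Exotic Hamiltonian fibrations and the non-finiteness of $\Ham(\CP^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for every $n\geq 6$ the group of Hamiltonian diffeomorphisms of $\CP^n$ has infinite-dimensional mod $7$ homology. It is therefore not homotopy equivalent to any Lie group, or to any finite complex. In the same dimensions we construct Hamiltonian $\CP^n$-fibrations that are projective bundles smoothly, but not symplectically. One of them is a smoothly trivial $\CP^{22}$-fibration over a three-dimensional complex. The fibrations are built from exotic spheres and are detected by exterior power operations in K-theory. Non-finiteness is then deduced from the Dwyer--Wilkerson theorem on centers of $p$-compact groups.
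\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

A Hamiltonian fibration is a fiber bundle whose structure group is the group $\Ham(M,\om)$ of Hamiltonian diffeomorphisms of its fiber \cite{GLS}. When the fiber is $\CP^n$ with the Fubini--Study form, the evident examples are the projective bundles, that is, the fibrations with structure group $PU(n+1)$. For $n\leq 2$ there are no others: the inclusion $PU(n+1)\to\Ham(\CP^n)$ is then a homotopy equivalence, by theorems of Smale for $n=1$ and of Gromov \cite{Gromov} for $n=2$.

For larger $n$, the literature shows that much of the topology of $PU(n+1)$ survives in $\Ham(\CP^n)$. Reznikov \cite{Reznikov} proved this for rational characteristic classes, Casals and Sp\'a\v{c}il \cite{CasalsSpacil} for homotopy groups, and Savelyev and Shelukhin \cite{SS} for K-theory. The last paper attaches to a prequantum fibration the family indices of its $Spin^c$-Dirac operators, and uses them to detect projective bundles. These results leave open whether $\Ham(\CP^n)$ has a finite-dimensional model, as it does in low dimensions. Our main result is that for $n\geq6$ it has none.

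\begin{thm}\label{thm:infinite}
Let $n\geq 6$. Then $H_*(\Ham(\CP^n);\F_p)$ is infinite-dimensional for $p=7$, and more generally for every prime $p\equiv 7 \pmod 8$ with $p\leq n+1$. In particular $\Ham(\CP^n)$ is not weakly homotopy equivalent to a finite CW complex, or to a finite-dimensional Lie group.
\end{thm}

The proof goes through the construction of new Hamiltonian fibrations. They are exotic only in the symplectic sense, since the underlying smooth fibrations are standard.

\begin{thm}\label{thm:fibrations}
Let $n\geq 6$. There is a Hamiltonian $\CP^n$-fibration over a finite complex which is isomorphic to a projective bundle as a smooth fibration, but is not isomorphic to any projective bundle as a Hamiltonian fibration.

If $n+1=p$ is a prime congruent to $7$ mod $8$, this fibration can be chosen smoothly trivial. If moreover $p\geq 23$, its base can be taken to be $S^2\cup_p e^3$, and the map $\pi_j PU(n+1)\to\pi_j\Ham(\CP^n)$ fails to be surjective for $j=1$ or for $j=2$.
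\end{thm}

We also obtain fibrations over spheres that the invariants of \cite{SS} cannot see.

\begin{cor}\label{cor:spheres}
Let $n\geq 6$. For infinitely many $j$ there is a prequantum $\CP^n$-fibration over $S^j$ with the following properties. All its K-theoretic invariants in the sense of \cite[Section 3]{SS} equal those of the trivial fibration, and its underlying Hamiltonian fibration is not isomorphic to a projective bundle.
\end{cor}

We describe the argument for $p=7$. Milnor \cite[Lemma 9.1]{Milnor} found a stably non-trivial vector bundle over $S^7\cup_7e^8$ that is topologically trivial. It exists because there is an exotic $7$-sphere of order $7$. Smoothing theory turns this bundle into families of compactly supported diffeomorphisms of $\R^6$ whose derivatives are non-trivial in K-theory. We let one such family act on $T^*\R^6$ through the position variables, and another through the momentum variables. Neither action has compact support, but their commutator does. The commutator is smoothly null-homotopic, while its derivative is a Samelson product that is essential in $U(7)$. This gives exotic fibrations with fiber $\CP^6$.

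Samelson products die under stabilization, so larger $n$ needs another idea. We spread the commutator over $\CP^n$, twisted by a circle action that fixes $\CP^6$. The normal directions then carry a non-zero weight, and this prevents them from killing the product. Finally, families supported in a small ball are central, up to coherent homotopy, in the subgroup of $\Ham(\CP^n)$ that fixes a frame. If this subgroup had finite mod $p$ homology, its center would be too small to contain our families.

\medskip

{\bf Related work.} Theorem \ref{thm:infinite} is a symplectic counterpart of the non-finiteness theorems of Antonelli, Burghelea and Kahn \cite{ABK} for diffeomorphism groups. Symplectomorphism groups larger than the isometry group are well known for ruled surfaces \cite{AbreuMcDuff} and for products of projective spaces \cite{Seidel}. Two papers are closest to our construction. Dimitroglou Rizell and Evans \cite{DRE} took commutators of cotangent lifts of exotic diffeomorphisms with a Dehn twist, and proved non-finiteness results for cotangent bundles of spheres. Casals, Keating and Smith \cite{CKS} realized Milnor--Munkres commutators by symplectomorphisms of a disc with a non-standard symplectic form. Our commutator follows the same Milnor--Munkres pattern. Producing periodic families of diffeomorphisms of $D^6$ by composition is an idea taken from Burghelea--Lashof \cite{BL} and Crowley--Schick--Steimle \cite{CSS1}. The untwisted case of our K-theory calculation is a periodic, mod $p$ form of Bott's calculation of Samelson products \cite{Bott}.

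\medskip

{\bf Organization of the paper.} Section \ref{sect:prelim} collects what we need about $\Ham(\CP^n)$, K-theory and smoothing theory. Section \ref{sect:commutator} constructs the commutator, and Section \ref{sect:suspension} moves it to higher dimensions. Section \ref{sect:K} contains the K-theory calculation. Theorem \ref{thm:fibrations} and Corollary \ref{cor:spheres} are proved in Section \ref{sect:examples}. Section \ref{sect:discussion} lists what remains open. Theorem \ref{thm:infinite} is proved in Section \ref{sect:p-compact}.

\section{Preliminaries}\label{sect:prelim}

Throughout, $p\equiv 7\pmod 8$ is a prime, $n\geq p-1$, and $k=n+1-p$. We write $P^j=S^{j-1}\cup_pe^j$ for the Moore space, so that $S^i\wedge P^j=P^{i+j}$.

A \emph{family} in $\Diff_c(\R^m)$ or $\Symp_c(\C^m)$ is a $C^\infty$-continuous map from a finite complex, all of whose values are supported in one compact set. Groups are pointed by the identity, and families over pointed spaces are pointed. These groups are locally modelled on convex sets. Hence a family over a product of a manifold and a complex can be made smooth along the manifold by a small homotopy, which is stationary on any closed set near which the family is the identity.

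For a symplectomorphism $F$ we denote by $D^uF$ the unitary part of its derivative, in the polar decomposition. A family $F:X\to\Symp_c(\C^m)$ thus gives a pointed map
\[ D^uF:S^{2m}\wedge X\to U(m). \]
Two uniformly close maps to a compact Lie group are homotopic along short geodesics. This homotopy is stationary where the maps agree, and is compatible with conjugation. We use it without further comment.

\subsection{Frames and derivatives}\label{sect:frames}

Put $\cH=\Ham(\CP^n)$. As $H^1(\CP^n;\R)=0$, this is the identity component of the symplectomorphism group. Let $o=[1:0:\dots:0]$, and let $\Hfr\subset\cH$ be the subgroup fixing $o$ and acting trivially on $T_o\CP^n$.

Evaluation on a unitary frame at $o$ is a fibration from $\cH$ onto the symplectic frame bundle, with fiber $\Hfr$. It maps $PU(n+1)$ homeomorphically onto the unitary frame bundle, which is a deformation retract (cf.\ \cite{CasalsSpacil}). Therefore multiplication is a weak equivalence
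\begin{equation}\label{eq:split}
PU(n+1)\times\Hfr\xrightarrow{\ \simeq\ }\cH .
\end{equation}

Let $S^1$ act on $\C^{n+1}=\C^p\oplus\C^k$ trivially on the first summand and by scalars on the second. It acts on $\CP^n$, fixing $\CP^{p-1}\ni o$ pointwise, and it acts on $\cH$ and $\Hfr$ by conjugation. The word \emph{equivariant} always refers to these actions, and to the Hopf action on spheres.

With the usual normalization, $\zeta\mapsto[\sqrt{1-|\zeta|^2}:\zeta]$ is an equivariant Darboux chart centered at $o$, defined on the open unit ball of $\C^n=\C^{p-1}\oplus\C^k$. Let $\cC$ be the identity component of the group of symplectomorphisms of $\C^n$ supported in the closed ball of radius $1/4$ about $(1/2,0,\dots,0)$. For $0<\epsilon\leq 1$ the formula $\zeta\mapsto\epsilon F(\zeta/\epsilon)$ in the chart defines equivariant homomorphisms
\[ \jmath_\epsilon:\cC\to\Hfr, \]
which depend continuously on $\epsilon$.

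At a line $\ell\in\CP^n$ we have $\C\oplus T_\ell\CP^n=\mathrm{Hom}(\ell,\C^{n+1})$. For $h\in\cH$, the map $1\oplus D^uh$ is thus a unitary isomorphism $\mathrm{Hom}(\ell,\C^{n+1})\to\mathrm{Hom}(h(\ell),\C^{n+1})$. It determines an element of $PU(n+1)$, and we obtain a continuous map
\[ \cD:\cH\to\Map(\CP^n,PU(n+1)). \]
For $a\in PU(n+1)$ we have $\cD(aha^{-1})(a\ell)=a\,\cD(h)(\ell)\,a^{-1}$. The derivative of the chart at $0$ is the standard identification of $\C^n$ with $T_o\CP^n$. Hence
\begin{equation}\label{eq:limit}
\cD(\jmath_\epsilon F)(\epsilon\zeta)\longrightarrow[1\oplus D^uF(\zeta)]\qquad(\epsilon\to0),
\end{equation}
uniformly for $|\zeta|\leq 1$ and for $F$ in a compact subset of $\cC$.

\subsection{K-theory of Moore spaces}

Let $\beta^r\in\til K(S^{2r})$ be the Bott class. The group $\til K(P^{2r})\cong\F_p$ is generated by the pull-back of $\beta^r$ under the pinch map, and $K^1(P^{2r})=0$. We use two facts about Moore spaces at an odd prime.

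\begin{itemize}
\item[(M1)] For $j\geq3$ there is a map $P^{j+2p-2}\to P^j$ inducing an isomorphism in K-theory. This is the Adams map, desuspended in \cite{CN}.
\item[(M2)] For $i,j\geq2$ we have $P^i\wedge P^j\simeq P^{i+j}\vee P^{i+j-1}$ \cite{Neisendorfer}. In particular there is a map $\iota:P^{i+j}\to P^i\wedge P^j$ that is an isomorphism on $H^{i+j}(-;\F_p)$.
\end{itemize}

Write $\lambda_t=\sum_j\lambda^jt^j$ for the total exterior power, and $\psi^j$ for the Adams operations.

\begin{lma}\label{lma:lambda}
Let $Y$ be a product of complex projective spaces, $z\in K(Y)$ and $r\geq1$. Then in $K(Y_+\wedge S^{2r})[[t]]$,
\[ \lambda_{-t}(z\beta^r)=1-\sum_{j\geq1}j^{r-1}\psi^j(z)\beta^r\,t^j. \]
\end{lma}

\begin{proof}
Let $r=1$. Since $\beta^2=0$ in $K(S^2)$, both sides turn sums into products, so we may assume that $z=L$ is a line bundle. As $1+\beta$ is also a line bundle,
\[ \lambda_{-t}(L\beta)=\frac{1-L(1+\beta)t}{1-Lt}=1-\sum_{j\geq1}L^j\beta\,t^j. \]
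For general $r$, pull back injectively to $Y\times(S^2)^{r}$. Then apply the case $r=1$ over $Y\times(S^2)^{r-1}$, and use $\psi^j\beta=j\beta$.
\end{proof}

\begin{df}\label{df:milnor}
A \emph{Milnor class} is a pointed map $a:P^j\to U(m)$, with $j\equiv p\pmod{2p-2}$, such that the bundle with clutching function $a$ generates $\til K(P^{j+1})$. A \emph{Milnor commutator} is a map homotopic to a composite
\[ P^{j_1+j_2}\xrightarrow{\ \iota\ }P^{j_1}\wedge P^{j_2}\xrightarrow{\langle a_1,a_2\rangle}U(m), \]
where $a_1,a_2$ are Milnor classes, $\langle a_1,a_2\rangle=a_1a_2a_1^{-1}a_2^{-1}$ is their Samelson product, and $\iota$ is as in (M2).
\end{df}

Both notions are preserved by the inclusions $U(m)\subset U(m+1)$. The pointwise inverse of a Milnor class is a Milnor class.

\subsection{Diffeomorphisms with essential derivative}

Let $\Top(m)$ be the homeomorphism group of $\R^m$, and put $X_m=\Top(m)/O(m)$. We use the following results for $m\geq6$.

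\begin{itemize}
\item[(S1)] There is a weak equivalence $\Diff_c(\R^m)\simeq\Omega^{m+1}X_m$, due to Morlet. Under it, the derivative $\Diff_c(\R^m)\to\Omega^mGL_m(\R)\simeq\Omega^mO(m)$ is induced by the connecting map $\Omega X_m\to O(m)$. See \cite{BL}, \cite[Essay V]{KS} and \cite{CSS2}. In particular, the derivative of any family becomes null-homotopic in $\Top(m)$.
\item[(S2)] The maps $X_m\to X_{m+1}$ and $X_m\to\Top/O$ are $(m+2)$-connected. For $j\geq7$, $\pi_j(\Top/O)$ is the group $\Theta_j$ of homotopy spheres \cite[Essay V]{KS}.
\item[(S3)] The group $\pi_{m+3}(X_{m+1},X_m)$ is the fundamental group of the concordance space of $D^m$ \cite{BL}. For $m\geq11$ it is $\Z/2$, by Igusa's stability theorem \cite{Igusa} and the equality $\pi_3\mathrm{Wh}^{\mathrm{Diff}}(*)=\Z/2$ (see \cite{Rognes}).
\end{itemize}
Fact (S3) is needed only for the last sentence of Theorem \ref{thm:fibrations}.

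\begin{prop}\label{prop:diffeos}
Suppose that either
\begin{enumerate}
\item $m=p-1$ and $e=1+i(2p-2)$ with $i\geq1$, or
\item $p\geq23$, $m=p-2$ and $e=2$.
\end{enumerate}
Then there is a family $\phi:P^e\to\Diff_c(\R^m)$ whose derivative
\[ S^m\wedge P^e\to GL_m(\R)\simeq O(m)\subset U(m) \]
is a Milnor class.
\end{prop}

\begin{proof}
Since $p\equiv7\pmod8$, the number $2$ is a square mod $p$, so $p$ divides $2^{(p-1)/2}-1$. By Kervaire--Milnor \cite{KM}, the latter number divides the order of $bP_{p+1}\subset\Theta_p$. Consider the exact sequence
\[ \Z=\pi_{p+1}BO\to\pi_{p+1}B\Top\to\Theta_p\to\pi_pBO=0. \]
The stable stems in degrees less than $2p-3$ have no $p$-torsion, and $p+1<2p-3$. So the finitely generated group $\pi_{p+1}B\Top$ agrees at $p$ with $\pi_{p+1}(G/\Top)=\Z$. As $p$ divides $|\Theta_p|$, the generator of $\pi_{p+1}BO$ becomes divisible by $p$ in $\pi_{p+1}B\Top$.

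It follows that the composite $P^{p+1}\to S^{p+1}\to BO$ of the pinch map and this generator lifts to $\Top/O$. By (S2) it lifts further to $X_{p-1}$. Its complexification generates $\til K(P^{p+1})$, because complexification is an isomorphism on $\pi_{p+1}$ when $8$ divides $p+1$.

In case (1), precompose the lift with $i$ Adams maps. In case (2), lift it to $X_{p-2}$. This is possible because, by (S2) and (S3), the only obstruction lies in $H^{p+1}(P^{p+1};\Z/2)=0$. In both cases we get a map $P^{m+1+e}\to X_m$ whose image in $\til K(P^{m+1+e})$ is a generator. By (S1), its adjoint is the required family.
\end{proof}

\section{Commutators of cotangent lifts}\label{sect:commutator}

Let $\phi_1:P^{e_1}\to\Diff_c(\R^m)$ and $\phi_2:P^{e_2}\to\Diff_c(\R^m)$ be families as in Proposition \ref{prop:diffeos}, rescaled to be supported in the unit ball. We suppress the parameters from the notation. On $\C^m=\R^m\times\R^m$ consider the symplectomorphisms
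\[ A(x,y)=\big(\phi_1(x),\,D\phi_1(x)^{-T}y\big),\qquad B(x,y)=\big(D\phi_2(y)^{-T}x,\,\phi_2(y)\big). \]
They are supported in the slabs $\{|x|\leq1\}$ and $\{|y|\leq1\}$ respectively.

If the supports of two diffeomorphisms $A',B'$ meet inside a compact set $K$, then $A'B'$ and $B'A'$ agree outside $K\cup A'^{-1}K\cup B'^{-1}K$. Thus
\[ G=A^{-1}B^{-1}AB:P^{e_1}\wedge P^{e_2}\to\Symp_c(\C^m) \]
is a well-defined family.

\begin{prop}\label{prop:derivative}
The map $D^uG:(S^m\wedge P^{e_1})\wedge(S^m\wedge P^{e_2})\to U(m)$ is homotopic to the Samelson product of two Milnor classes.
\end{prop}

\begin{proof}
We deform $DG$ through pointed maps from the smash product to $Sp(2m,\R)$. Write $z=(x,y)$. From $BA\circ G=AB$ we get $DG(z)=D(BA)(Gz)^{-1}D(AB)(z)$. Moving $Gz$ to $z$ along a straight line deforms this to
\begin{equation}\label{eq:four}
DA(z)^{-1}\,DB(Az)^{-1}\,DA(Bz)\,DB(z).
\end{equation}

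Next replace the functions $DA(x,y)$ and $DB(x,y)$ in \eqref{eq:four} by $DA(x,\tau y)$ and $DB(\tau x,y)$, with $\tau$ going from $1$ to $0$. The support stays compact. Indeed, if $|x|$ is large then the $x$-coordinates of both $z$ and $Bz$ lie outside the unit ball. So the two factors $DA$ equal $1$, and the two factors $DB$ cancel because $Az=z$. The case of large $|y|$, and the case where a parameter is at the base point, are similar. We arrive at
\begin{equation}\label{eq:four2}
\alpha_1(x)^{-1}\,\alpha_2(\mu_1(x)y)^{-1}\,\alpha_1(\mu_2(y)x)\,\alpha_2(y),
\end{equation}
where $\alpha_1=\diag(D\phi_1,D\phi_1^{-T})$, $\alpha_2=\diag(D\phi_2^{-T},D\phi_2)$ and $\mu_i=D\phi_i^{-T}$.

The group $\Top(m)$ acts on $S^m=\R^m\cup\{\infty\}$ and fixes $\infty$. By the same cancellation, \eqref{eq:four2} defines a map on the smash product for \emph{any} pointed maps $\mu_i:S^m\wedge P^{e_i}\to\Top(m)$. A matrix and its inverse transpose have the same orthogonal part, so our $\mu_i$ is homotopic to $D\phi_i$. By (S1) it is null-homotopic in $\Top(m)$. Hence \eqref{eq:four2} is homotopic to $\alpha_1^{-1}\alpha_2^{-1}\alpha_1\alpha_2$.

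Finally, $\alpha_i$ is homotopic to the orthogonal part of $D\phi_i$, viewed in $O(m)\subset U(m)$. This is a Milnor class, and so is its inverse.
\end{proof}

\begin{prop}\label{prop:smooth}
The family $G$ is null-homotopic in $\Diff_c(\C^m)$.
\end{prop}

\begin{proof}
For a matrix-valued function $\mu$ put $\gamma_\mu(x,y)=(x,\mu(x)y)$. Write $\phi=\phi_1$ and $f=\phi-\id$, so that $A=(\phi\times\id)\circ\gamma_{D\phi^{-T}}$. We deform $\gamma_{D\phi^{-T}}$ to $\phi\times\id$ through diffeomorphisms supported in $\{|x|\leq1+|y|\}$.

First deform it to $\gamma_{D\phi}$, using the polar decomposition. Then follow the two paths
\[ \big(x,\ \tau f(x)+D\phi(x)y\big)\qquad\text{and}\qquad\Big(x,\ f(x)+\frac{\phi(x+\tau y)-\phi(x)}{\tau}\Big),\qquad 0\leq\tau\leq1. \]
They lead to $(x,y+f(x+y))$. Then let $\tau$ go from $1$ to $0$ in
\[ \big(x+(1-\tau^2)f(x+\tau y),\ y+\tau f(x+\tau y)\big). \]
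This map is a diffeomorphism, since it is $\phi\times\id$ in the linear coordinates $(x+\tau y,\ \tau x-(1-\tau^2)y)$. At $\tau=0$ it is $\phi\times\id$. All these paths have the stated support, and they are constant if $\phi=\id$.

Thus $A$ is deformed to $\phi_1^2\times\id$. During the deformation its support meets that of $B$ inside $\{|x|\leq2,\ |y|\leq1\}$, so the commutator stays compactly supported. Now $\phi_1^2\times\id$ is again supported in $\{|x|\leq1\}$, and we deform $B$ to $\id\times\phi_2^2$ in the same way. The two resulting families commute.
\end{proof}

\section{Suspension of families}\label{sect:suspension}

\subsection{Weak coupling}

The following standard argument (cf.\ \cite{GLS}) trades parameters for dimensions.

\begin{lma}\label{lma:coupling}
Let $X$ be a finite complex. Let $f_{\sigma,z}\in\Symp_c(\C^m)$ depend continuously on $\sigma\in X$ and smoothly on $z\in\C^l$, with a common compact support, and be the identity for large $|z|$. For $R>0$ put $\til F_\sigma(w,z)=(f_{\sigma,z/R}(w),z)$. For all large $R$, the family $\til F$ is homotopic in $\Diff_c(\C^{m+l})$ to a family $F:X\to\Symp_c(\C^{m+l})$ with
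\[ DF_\sigma(w,z)=Df_{\sigma,z/R}(w)\oplus1+O(1/R) \]
uniformly. The construction commutes with unitary changes of the variable $z$, and the homotopy is constant at those $\sigma$ for which $f_{\sigma,z}=\id$ for all $z$.
\end{lma}

\begin{proof}
Let $\lambda$ be a primitive of the symplectic form of $\C^m$, and let $h(\cdot,z)$ be the compactly supported primitive of $f_{\sigma,z}^*\lambda-\lambda$. Take first $R=1$, and put $\vartheta=\til F^*\lambda-\lambda-dh$. This $1$-form on $\C^{m+l}$ has compact support and vanishes on the tangent spaces of the slices $\C^m\times\{z\}$.

For general $R$ we have $\til F^*\om=\om+d\vartheta_R$, where $\vartheta_R$ is the pull-back of $\vartheta$ under $(w,z)\mapsto(w,z/R)$. As $\vartheta$ involves only the differentials of the $z$-coordinates, $\vartheta_R$ and all its derivatives are $O(1/R)$. So for large $R$ the forms $\om_\tau=\om+\tau\,d\vartheta_R$, $0\leq\tau\leq1$, are symplectic.

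Let $\chi_\tau$ be the flow of the vector field $Z_\tau$ given by $\om_\tau(Z_\tau,\cdot)=-\vartheta_R$. It has compact support, satisfies $\chi_\tau^*\om_\tau=\om$, and is $O(1/R)$-close to the identity in $C^1$. The homotopy $\til F\circ\chi_\tau$ and its endpoint $F$ have the required properties.
\end{proof}

\begin{cor}\label{cor:seed}
Let $d=2+i(2p-2)$ with $i\geq2$, or let $d=2$ and $p\geq23$. There is a family $G:P^d\to\Symp_c(\C^{p-1})$ that is null-homotopic in $\Diff_c(\C^{p-1})$, and for which $D^uG$ is a Milnor commutator.
\end{cor}

\begin{proof}
In the first case, apply Section \ref{sect:commutator} to two families from Proposition \ref{prop:diffeos}(1), and precompose with $\iota:P^{e_1+e_2}\to P^{e_1}\wedge P^{e_2}$.

In the second case, Proposition \ref{prop:diffeos}(2) gives in the same way a family $G':P^4\to\Symp_c(\C^{p-2})$ with both properties. We may assume that it is the identity near the base point. Write $P^4=(\C\cup\{\infty\})\wedge P^2$, smooth along $\C$, and apply Lemma \ref{lma:coupling} with $l=1$. The resulting family $G$ has $D^uG\simeq D^uG'\oplus1$. A null-homotopy of $G'$ in $\Diff_c$, smoothed along $\C$, induces one of $\til F$, and hence of $G$.
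\end{proof}

\subsection{Twisting by the circle action}\label{sect:twist}

Let $\Lambda$ be the line bundle on a complex projective space associated to the Hopf bundle by the standard character, and put $v=\Lambda-1$.

\begin{lma}\label{lma:kappa}
Let $k\geq1$. There is an integer $M\geq k$ with the following property. For $N=M+pk$, there is a map $\kappa:\CP^{N+k}\to S^{2M}$ which sends a neighborhood of a given linear subspace $\CP^{k-1}$ to the base point, and for which $\kappa^*\beta^M$ is $v^M$ times a unit.
\end{lma}

\begin{proof}
The quotient $\CP^{N+k}/\CP^{M-1}$ is the Thom space of $\mathcal O(1)^{\oplus M}$ over $\CP^{(p+1)k}$. The group $J(\CP^{(p+1)k})$ is finite \cite{Atiyah}. If $M$ is a large multiple of its order, the sphere bundle of $\mathcal O(1)^{\oplus M}$ is fiber homotopy trivial. The Thom space then maps to $S^{2M}$ with degree one on the bottom cell. Choose $\CP^{M-1}$ to contain $\CP^{k-1}$, compose with the quotient map, and make the result constant near $\CP^{k-1}$ by a homotopy. The class $\kappa^*\beta^M$ lies in the ideal $(v^M)$ and is congruent to $\pm v^M$ modulo $v^{M+1}$.
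\end{proof}

Fix such $M$, $N$ and $\kappa$. We write points of $\CP^{N+k}$ as $[b:z]$, with $b\in\C^{N+1}$ and $z\in\C^k$, and take $\CP^{k-1}=\{b=0\}$.

Let $G$ be a family from Corollary \ref{cor:seed} with $q=d-2M\geq2$, equal to the identity near the base point. Put $Q=P^q$, so that $P^d=S^{2M}\wedge Q$. Note that $q$ is even and can be arbitrarily large. For $b\in S^{2N+1}$, $\sigma\in Q$ and $z\in\C^k$ set
\[ f_{(b,\sigma),z}=G\big(\kappa[b:z]\wedge\sigma\big)\in\Symp_c(\C^{p-1}). \]
After a small homotopy this depends smoothly on $[b:z]\in\CP^{N+k}$. It is the identity if $|z|$ is large or $\sigma$ is the base point. It does not change when $b$ and $z$ are multiplied by the same unit scalar.

Lemma \ref{lma:coupling} therefore gives an equivariant family in $\Symp_c(\C^n)$. We conjugate it by a dilation and by a translation along $\C^{p-1}$, both of which commute with $S^1$, and obtain an equivariant family
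\begin{equation}\label{eq:F}
F:S^{2N+1}_+\wedge Q\to\cC.
\end{equation}
If $k=0$ we take $M=N=0$ and let $\kappa$ send $\CP^0$ to the non-base point of $S^0$. Then $q=d$, and $F$ is just $G$, rescaled and translated.

\section{A K-theoretic obstruction}\label{sect:K}

Put $Y=\CP^{p-1}\times\CP^N$, where $\CP^N=\{z=0\}\subset\CP^{N+k}$. From now on $\Lambda$ and $v$ are pulled back from $\CP^N$, and $u$ is the corresponding generator for $\CP^{p-1}$. Thus $K(Y)=\Z[u,v]/(u^p,v^{N+1})$. Let $c:\CP^{p-1}\to S^{2p-2}$ be a map of degree one, and consider the composite
\[ \Delta:Y_+\wedge Q\xrightarrow{c\wedge\kappa\wedge\id}S^{2p-2}\wedge S^{2M}\wedge Q=S^{2p-2}\wedge P^d\xrightarrow{1\oplus D^uG}U(p). \]

\begin{prop}\label{prop:K}
The automorphism $\Delta\oplus1$ of the vector bundle $V=\C^p\oplus\Lambda^{\oplus k}$ over $Y\times Q$ is not homotopic to the identity.
\end{prop}

\begin{proof}
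Suppose that it is. We construct a vector bundle whose total exterior power cannot be a polynomial.

\emph{Step 1: the bundle.} Since $1\oplus D^uG$ is a Milnor commutator, we may assume that $\Delta=\langle a_1,a_2\rangle\circ\mu$. Here $a_i:P^{2r_i-1}\to U(p)$ are Milnor classes, so that $r_i\equiv(p+1)/2\pmod{p-1}$, and
\[ \mu=\iota\circ(c\wedge\kappa\wedge\id):Y_+\wedge Q\to P^{2r_1-1}\wedge P^{2r_2-1}. \]
Let $E$ be the rank $p$ bundle on $W=P^{2r_1}\vee P^{2r_2}$ with clutching functions $a_1,a_2$. Its class is $p+\xi_1+\xi_2$, where $\xi_i$ generates $\til K(P^{2r_i})$.

Let $w:\Sigma(P^{2r_1-1}\wedge P^{2r_2-1})\to W$ be the universal Whitehead product, the adjoint of the commutator. The bundle $w^*E$ has clutching function $\langle a_1,a_2\rangle$. The mapping cone of $w$ is homotopy equivalent, relative to $W$, to $P^{2r_1}\times P^{2r_2}$ \cite{Arkowitz}.

Form the space
\[ T=(Y\times W)\cup(Y\times\mathrm{Cone}(\Sigma Q)), \]
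glued by the map $Y\times\Sigma Q\to Y\times W$ whose components are the projection to $Y$ and $w\circ\Sigma\mu$. The pull-back of $E\oplus\Lambda^{\oplus k}$ under this map has clutching function $\Delta\oplus1$. By our assumption it extends over $Y\times\mathrm{Cone}(\Sigma Q)$. Hence $E\oplus\Lambda^{\oplus k}$ extends to a vector bundle $\mathcal V$ on $T$.

\emph{Step 2: the ring $K(T)$.} The map $\mu$ induces a map $T\to Y\times P^{2r_1}\times P^{2r_2}$, along which we pull back $K(Y)$, $\xi_1$ and $\xi_2$. We have $T/(Y\times W)=Y_+\wedge P^{q+2}$ and $K^1(Y\times W)=0$. So there is a splitting of $K(Y)$-modules
\[ K(T)=K(Y)\oplus K(Y)\xi_1\oplus K(Y)\xi_2\oplus I,\qquad I=\til K(Y_+\wedge P^{q+2})\cong K(Y)/p. \]
The class $\xi_i$ pulls back to zero on $Y\times\mathrm{Cone}(\Sigma Q)$, so $\xi_iI=0$. The product $\theta=\xi_1\xi_2$ lies in $I$. It is the pull-back under $\Sigma^2\mu$ of a generator of $\til K(P^{2r_1}\wedge P^{2r_2})\cong\F_p$, a group generated by the Bott class of the top cell. By (M2) and Lemma \ref{lma:kappa},
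\begin{equation}\label{eq:theta}
\theta=u^{p-1}v^M\cdot(\text{a unit})\quad\text{in } I\cong\F_p[u,v]/(u^p,v^{N+1}).
\end{equation}

\emph{Step 3: exterior powers.} We have $[\mathcal V]=p+k\Lambda+\xi_1+\xi_2+\eta$ for some $\eta\in I$. The classes $\xi_i$ and $\eta$ are pulled back from $S^{2r_i}$ and $Y_+\wedge S^{q+2}$, so Lemma \ref{lma:lambda} applies to them. Modulo $p$, the number $j^{r_i-1}\equiv j^{(p-1)/2}$ is the Legendre symbol of $j$. Therefore
\[ \lambda_{-t}(\xi_i)=1-\alpha(t)\xi_i,\qquad \alpha(t)=\sum_{j\geq1}\Big(\frac jp\Big)t^j. \]
Likewise $\lambda_{-t}(\eta)=1+\delta(t)$ with $\delta\in I[[t]]$. The coefficient of $t^j$ in $\delta$ is a multiple of $j^{q/2}$, and $q\geq2$. So this coefficient vanishes whenever $p$ divides $j$.

Since $\mathcal V$ is a vector bundle,
\[ \lambda_{-t}(\mathcal V)=(1-t)^p(1-\Lambda t)^k(1-\alpha\xi_1)(1-\alpha\xi_2)(1+\delta) \]
is a polynomial in $t$. So is its component in $I$, which is $(1-t)^p(1-\Lambda t)^k(\alpha^2\theta+\delta)$. Multiplying by $(1-\Lambda t)^{k(p-1)}$ and using $pI=0$, we find that
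\begin{equation}\label{eq:poly}
(1-t^p)(1-\Lambda^pt^p)^k\big(\alpha(t)^2\theta+\delta(t)\big)\in I[t].
\end{equation}

Keep only the terms of \eqref{eq:poly} whose exponent is divisible by $p$, and put $s=t^p$. This removes the unknown series $\delta$. As $p\equiv3\pmod4$, the coefficient of $t^{pj}$ in $\alpha^2$ is
\[ \sum_{0<i<pj}\Big(\frac ip\Big)\Big(\frac{-i}p\Big)=-(p-1)j\equiv j\pmod p. \]
Since $\sum_jjs^j=s/(1-s)^2$, we conclude that
\[ \frac{s\,(1-\Lambda^ps)^k\,\theta}{1-s} \]
is a polynomial in $s$. Its numerator must then vanish at $s=1$. Now $1-\Lambda^p\equiv-v^p\pmod p$, so $v^{pk}\theta=0$. This contradicts \eqref{eq:theta}, because $M+pk=N$.
\end{proof}

\section{Examples of exotic fibrations}\label{sect:examples}

Let $F$ be the family \eqref{eq:F}, and put
\[ g=\jmath_\epsilon\circ F:S^{2N+1}\times Q\to\Hfr. \]
Its equivariant homotopy class does not depend on $\epsilon$. We call an equivariant map to a group \emph{null} if it is equivariantly homotopic to the constant map at the identity.

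\begin{thm}\label{thm:family}
The map $g$ is null in $\Diff(\CP^n)$, but it is not null in $\cH$.
\end{thm}

\begin{proof}
By Lemma \ref{lma:coupling}, before rescaling and translating, $F$ is equivariantly homotopic in $\Diff_c(\C^n)$ to $\til F$. A null-homotopy of $G$ in $\Diff_c(\C^{p-1})$, composed with $\kappa$ and smoothed along $\CP^{N+k}$, shows that $\til F$ is null. For small $\epsilon$ these homotopies fit in the Darboux chart. This proves the first claim.

For the second, restrict $\cD(g)$ to the fixed component $\CP^{p-1}$. We get an equivariant map
\[ S^{2N+1}\times\CP^{p-1}\times Q\to PU(n+1), \]
which is the same as a projective unitary automorphism of $V$ over $Y\times Q$. We take $R$ large in Lemma \ref{lma:coupling}, and then $\epsilon$ small. By \eqref{eq:limit}, and by that lemma at $z=0$, this automorphism is homotopic to the projectivization of $\Delta\oplus1$.

If $g$ were null in $\cH$, this projectivization would be homotopic to the identity. Lifting the homotopy, we would deform $\Delta\oplus1$ to multiplication by a function $Y\times Q\to S^1$. Such a function is null-homotopic, as $H^1(Y\times Q;\Z)=0$. This contradicts Proposition \ref{prop:K}.
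\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibrations}]
For general $n\geq6$ take $p=7$. The map $g$ is a family, parametrized by $Q$, of Hamiltonian automorphisms of the projective bundle
\[ \bP(V)=S^{2N+1}\times_{S^1}\CP^n\to\CP^N. \]
Clutching with $g$ gives a Hamiltonian fibration $\mathcal M\to\CP^N\times\Sigma Q$. Let $\mathcal M_0$ be the pull-back of $\bP(V)$ to the same base. For either structure group, an isomorphism $\mathcal M\cong\mathcal M_0$ exists if and only if the clutching function is null. By Theorem \ref{thm:family}, the two fibrations are isomorphic smoothly, but not as Hamiltonian fibrations.

Suppose that $\mathcal M$ is isomorphic, as a Hamiltonian fibration, to some projective bundle $\mathcal M'$. Since $g$ takes values in $\Hfr$, the point $o$ defines a section of $\mathcal M$. The vertical tangent bundle along it is $\C^{p-1}\oplus\Lambda^{\oplus k}$. So $\mathcal M'$ has a section along which the vertical tangent bundle is isomorphic to this one, as a symplectic and hence as a complex vector bundle. The stabilizer of $o$ in $PU(n+1)$ is $U(n)$, acting on $T_o\CP^n$ in the standard way. It follows that $\mathcal M'\cong\bP(\C\oplus\C^{p-1}\oplus\Lambda^{\oplus k})=\mathcal M_0$, a contradiction.

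If $n+1$ is a prime congruent to $7$ mod $8$, take $p=n+1$. Then $k=N=0$ and $\mathcal M_0$ is trivial. If $p\geq23$ we can take $Q=P^2$ by Corollary \ref{cor:seed}, so that the base is $P^3=S^2\cup_pe^3$. In this case $g:P^2\to\Hfr$ is essential, so $\pi_1\Hfr$ and $\pi_2\Hfr$ cannot both vanish. The last claim follows from \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spheres}]
Take $p=7$ and $q\geq4$. The obstructions to $g$ being null in $\Hfr$ lie in the groups $\til H^j(\CP^N_+\wedge P^q;\pi_j\Hfr)$, so one of these is non-zero, and it has $j\geq q-1$. Since $q$ is even, this group is a sum of copies of $\pi_j\Hfr/p$ if $j$ is even, and of copies of the kernel of multiplication by $p$ on $\pi_j\Hfr$ if $j$ is odd. So there is a non-zero class $x\in\pi_j\Hfr$ such that $j$ is even or $x$ is torsion.

By \eqref{eq:split}, the Hamiltonian fibration over $S^{j+1}$ with clutching function $x$ is not a projective bundle. The structure group $\cQ(n+1)$ of prequantum $\CP^n$-fibrations is a circle extension of $\cH$, and $j\geq3$. So $x$ lifts uniquely to $\pi_j\cQ(n+1)$, with the same order.

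Each invariant of \cite[Section 3]{SS} is pulled back from a K-theory class on $B\cQ(n+1)$. After subtracting its value on the trivial fibration, it is therefore a homomorphism $\pi_j\cQ(n+1)\to\til K(S^{j+1})$. The target is zero for even $j$ and torsion-free for odd $j$, so the homomorphism kills $x$. As $q$ can be arbitrarily large, infinitely many $j$ occur.
\end{proof}

\section{Discussion}\label{sect:discussion}

The bound $n\geq6$ comes from Proposition \ref{prop:diffeos}, which starts from an exotic $7$-sphere viewed as a diffeomorphism of $\R^6$. All our families are parametrized by torsion complexes, so they give no rational information. This leaves two natural questions.

\begin{qtn}
Is $PU(n+1)\to\Ham(\CP^n)$ a homotopy equivalence for $n=3,4,5$?
\end{qtn}

\begin{qtn}
Is $PU(n+1)\to\Ham(\CP^n)$ a rational homotopy equivalence for all $n$?
\end{qtn}

\begin{rmk}
Savelyev and Shelukhin ask in \cite{SS} whether $BU(n+1)\to B\cQ(n+1)$ has a left homotopy inverse. We do not settle this. The subgroup $\Hfr$ lifts to $\cQ(n+1)$, by requiring the lift to act trivially over $o$, and \eqref{eq:split} gives $\cQ(n+1)\simeq U(n+1)\times\Hfr$. So Theorem \ref{thm:infinite} also holds for $\cQ(n+1)$, the identity component of the strict contactomorphism group of the standard sphere $S^{2n+1}$. If a left inverse exists for some $n\geq6$, the loop space of its homotopy fiber has infinite-dimensional mod $7$ homology.
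\end{rmk}

\section{Methods of \texorpdfstring{$p$}{p}-compact groups}\label{sect:p-compact}

We now prove Theorem \ref{thm:infinite}. We use the bar construction $B$, which is a continuous functor and preserves products. Weinstein charts make all the groups below metrizable Fr\'echet manifolds, so they are well pointed and have the homotopy type of CW complexes.

\subsection{Centers}

Let $\Gamma$ be a connected topological group with $H_*(\Gamma;\F_p)$ finite-dimensional. Then the $p$-completion $X=(B\Gamma)^\wedge_p$ is the classifying space of a $p$-compact group \cite{DW1}. Dwyer and Wilkerson \cite{DW2} prove that the component $\Map(X,X)_{\id}$ is the classifying space of the center of this $p$-compact group, and that the center is the product of a $p$-completed torus and a finite abelian $p$-group. In particular
\begin{equation}\label{eq:DW}
\pi_i\Map(X,X)_{\id}=0\qquad\text{for } i\geq3.
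\end{equation}

\begin{lma}\label{lma:center}
Let $\Gamma$ be as above, let $\rho:\cT\to B\Gamma$ be a weak equivalence from a space of CW homotopy type, and put $Z=\Map(\cT,B\Gamma)_\rho$, pointed by $\rho$. Then $\Map_*(P^j,Z)$ is weakly contractible for $j\geq4$.
\end{lma}

\begin{proof}
This space is the space of sections of a fibration over $\cT$, whose fiber over $x$ is $\Map_*(P^j,(B\Gamma,\rho(x)))$. Since $B\Gamma$ is simply connected, completion is an isomorphism on mod $p$ homotopy groups and on mod $p$ homology, and $X$ is $p$-complete \cite{BK}. So replacing $B\Gamma$ by $X$ changes neither the fibers nor the space of sections, up to weak equivalence. Moreover $\Map(\cT,X)\simeq\Map(X,X)$. As $P^j$ is $2$-connected, the claim follows from \eqref{eq:DW}.
\end{proof}

\subsection{Small balls are central}

For $i\geq1$, let $\cH_i\subset\Hfr$ consist of the elements that are the identity on the ball of radius $2^{-i}$ in the Darboux chart. Let $\cT$ be the mapping telescope of $B\cH_1\to B\cH_2\to\cdots$, and let $\rho:\cT\to B\Hfr$ be the natural map. It is equivariant.

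\begin{lma}\label{lma:telescope}
The map $\rho$ is a weak equivalence.
\end{lma}

\begin{proof}
Let $h$ range over a compact family in $\Hfr$. In the chart, the maps $h_\tau(\zeta)=h(\tau\zeta)/\tau$, with $h_0=\id$, form a smooth path of symplectic embeddings of a small ball that does not depend on $h$. They fix the origin to first order.

Normalize the Hamiltonians generating this path to vanish at the origin, and cut them off by a fixed bump function. They generate a path $h'_\tau$ in $\Hfr$, depending continuously on $h$, which agrees with $h_\tau$ on a smaller ball. Then $(h'_\tau)^{-1}h$ deforms the family into $\cH_i$ for some large $i$.

If $h$ already lies in some $\cH_{i'}$, the Hamiltonians vanish on the corresponding ball, and the deformation stays in $\cH_{i'}$. Hence $\mathrm{colim}_i\,\pi_*\cH_i\to\pi_*\Hfr$ is bijective.
\end{proof}

\begin{lma}\label{lma:central}
The map $B\jmath_{1/2}:B\cC\to B\Hfr$ factors, by pointed equivariant maps, through $Z=\Map(\cT,B\Hfr)_\rho$.
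\end{lma}

\begin{proof}
For $\epsilon\leq2^{-i}$, the subgroups $\jmath_\epsilon(\cC)$ and $\cH_i$ have disjoint supports. So $(F,h)\mapsto\jmath_\epsilon(F)h$ is an equivariant homomorphism $\cC\times\cH_i\to\Hfr$. Apply $B$, and let $\epsilon$ run from $2^{-i}$ to $2^{-i-1}$ along the $i$-th cylinder of the telescope. These maps fit together into an equivariant map
\[ B\cC\times\cT\to B\Hfr. \]
It restricts to $\rho$ on $*\times\cT$. It restricts to $B\jmath_{1/2}$ on $B\cC\times*$, where $*$ is the base point at the start of the telescope. Its adjoint $B\cC\to Z$, followed by evaluation at $*$, is the required factorization.
\end{proof}

\subsection{Proof of Theorem \ref{thm:infinite}}

Suppose that $H_*(\cH;\F_p)$ is finite-dimensional. By \eqref{eq:split}, the group $\Hfr$ is connected and has finite-dimensional mod $p$ homology. Take the family $F$ of \eqref{eq:F} with $q\geq4$, and view $g=\jmath_{1/2}\circ F$ as an equivariant map
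\[ S^{2N+1}\to\Map_*(Q,\Hfr). \]
The natural map $\Hfr\to\Omega B\Hfr$ induces a map
\begin{equation}\label{eq:loop}
\Map_*(Q,\Hfr)\to\Map_*(\Sigma Q,B\Hfr),
\end{equation}
which is equivariant and is a weak equivalence. By Lemma \ref{lma:central}, the composite of $g$ with \eqref{eq:loop} factors through the pointed $S^1$-space $\Map_*(\Sigma Q,Z)$. By Lemmas \ref{lma:center} and \ref{lma:telescope}, this space is weakly contractible.

The sphere $S^{2N+1}$ is a free $S^1$-CW complex. So an equivariant map that is a weak equivalence induces a bijection on equivariant homotopy classes of maps out of it. Applying this first to the base point of $\Map_*(\Sigma Q,Z)$, and then to \eqref{eq:loop}, we see that $g$ is null in $\Hfr$. This contradicts Theorem \ref{thm:family}, so $H_*(\cH;\F_p)$ is infinite-dimensional.

The last assertion of the theorem follows because $\cH$ is connected, and a connected Lie group is homotopy equivalent to a closed manifold. \qed

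\begin{thebibliography}{99}

\bibitem{AbreuMcDuff} M.~Abreu and D.~McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. 13 (2000), 971--1009.

\bibitem{ABK} P.~L. Antonelli, D.~Burghelea, and P.~J. Kahn, \emph{The non-finite homotopy type of some diffeomorphism groups}, Topology 11 (1972), 1--49.

\bibitem{Arkowitz} M.~Arkowitz, \emph{The generalized Whitehead product}, Pacific J. Math. 12 (1962), 7--23.

\bibitem{Atiyah} M.~F. Atiyah, \emph{Thom complexes}, Proc. London Math. Soc. (3) 11 (1961), 291--310.

\bibitem{Bott} R.~Bott, \emph{A note on the Samelson product in the classical groups}, Comment. Math. Helv. 34 (1960), 249--256.

\bibitem{BK} A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{BL} D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of diffeomorphisms. I, II}, Trans. Amer. Math. Soc. 196 (1974), 1--50.

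\bibitem{CKS} R.~Casals, A.~Keating, and I.~Smith, \emph{Symplectomorphisms of exotic discs}, J. \'Ec. polytech. Math. 5 (2018); arXiv:1703.05403.

\bibitem{CasalsSpacil} R.~Casals and O.~Sp\'a\v{c}il, \emph{Chern--Weil theory and the group of strict contactomorphisms}, J. Topol. Anal. 8 (2016); arXiv:1409.1913.

\bibitem{CN} F.~R. Cohen and J.~A. Neisendorfer, \emph{Note on desuspending the Adams map}, Math. Proc. Cambridge Philos. Soc. 99 (1986), 59--64.

\bibitem{CSS1} D.~Crowley, T.~Schick, and W.~Steimle, \emph{Harmonic spinors and metrics of positive curvature via the Gromoll filtration and Toda brackets}, J. Topol. 11 (2018); arXiv:1612.04660.

\bibitem{CSS2} D.~Crowley, T.~Schick, and W.~Steimle, \emph{The derivative map for diffeomorphism of disks: an example}, Geom. Topol. 27 (2023); arXiv:2012.13634.

\bibitem{DRE} G.~Dimitroglou Rizell and J.~D. Evans, \emph{Exotic spheres and the topology of symplectomorphism groups}, J. Topol. 8 (2015); arXiv:1407.3173.

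\bibitem{DW1} W.~G. Dwyer and C.~W. Wilkerson, \emph{Homotopy fixed-point methods for Lie groups and finite loop spaces}, Ann. of Math. (2) 139 (1994), 395--442.

\bibitem{DW2} W.~G. Dwyer and C.~W. Wilkerson, \emph{The center of a $p$-compact group}, in The \v{C}ech centennial, Contemp. Math. 181, Amer. Math. Soc., 1995, 119--157.

\bibitem{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{GLS} V.~Guillemin, E.~Lerman, and S.~Sternberg, \emph{Symplectic fibrations and multiplicity diagrams}, Cambridge University Press, 1996.

\bibitem{Igusa} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, K-Theory 2 (1988), 1--355.

\bibitem{KM} M.~A. Kervaire and J.~W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. (2) 77 (1963), 504--537.

\bibitem{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton University Press, 1977.

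\bibitem{Milnor} J.~Milnor, \emph{Microbundles. I}, Topology 3, suppl. 1 (1964), 53--80.

\bibitem{Neisendorfer} J.~A. Neisendorfer, \emph{Primary homotopy theory}, Mem. Amer. Math. Soc. 25 (1980), no. 232.

\bibitem{Reznikov} A.~G. Reznikov, \emph{Characteristic classes in symplectic topology}, Selecta Math. (N.S.) 3 (1997), 601--642.

\bibitem{Rognes} J.~Rognes, \emph{Two-primary algebraic K-theory of pointed spaces}, Topology 41 (2002), 873--926.

\bibitem{SS} Y.~Savelyev and E.~Shelukhin, \emph{K-theoretic invariants of Hamiltonian fibrations}, J. Symplectic Geom. 18 (2020); arXiv:1508.06793.

\bibitem{Seidel} P.~Seidel, \emph{On the group of symplectic automorphisms of $\CP^m\times\CP^n$}, in Northern California Symplectic Geometry Seminar, Amer. Math. Soc. Transl. Ser. 2, vol. 196, 1999, 237--250.

\end{thebibliography}

\end{document}
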